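\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\on}{\operatorname}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Area identity for min-max families of two-dimensional cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a closed Riemannian manifold of any dimension, the Almgren-Pitts width of every homotopy class of families of two-dimensional cycles is a limit of areas of closed branched minimal surfaces. The coefficients may be $\Z$ or $\Z_2$. The proof combines an energy identity for a Sacks-Uhlenbeck type approximation with varying conformal structure and an approximation of families of cycles by families of parametrized surfaces of varying topology.
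\end{abstract}

\maketitle

\section{Introduction}
Let $(N^n,g)$ be a smooth closed Riemannian manifold, isometrically embedded in $\R^d$. For a closed Riemannian surface $(S,h)$ and $u\in W^{1,2}(S,N)$ we have
\begin{align}
\Area(u)\le E(u,h)=\frac12\int_S|\nabla u|^2dv_h,
\end{align}
with equality exactly when $u$ is weakly conformal. A weakly conformal harmonic map $u:\Sigma\to N$ of a closed surface, non-constant on each component, is called a \emph{closed branched minimal surface}. We allow $\Sigma$ to be disconnected, non-orientable or empty.

There are two min-max theories for two-dimensional area. The first goes back to Sacks \& Uhlenbeck \cite{SU}. It works with maps from a fixed surface and regularizes $E$. Lamm \cite{Lamm} proved that under an entropy condition no energy is lost when the regularization is removed, so that the min-max value is accounted for by smooth objects. However, this theory only sees families of one topological type. The second is due to Almgren \cite{Al62,Al65} and Pitts \cite{Pitts}. It works with cycles, places no restriction on the topology, and has non-trivial min-max classes in every closed manifold of dimension $n\ge3$. For $n\ge4$, however, its min-max values are in general only known to be masses of stationary integral varifolds, which may be singular along curves or worse. Our aim is to show that these values are nevertheless governed by classical minimal surfaces.

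Let $\G$ be $\Z$ or $\Z_2$, and let $\mathcal Z$ be the space of two-dimensional flat cycles of finite mass in $N$ with coefficients in $\G$, with the flat topology. Let $Q$ be a compact connected polyhedron. A \emph{sweepout} is a continuous map $\Phi:Q\to\mathcal Z$ which has no concentration of mass, that is,
\begin{align}
\mu(\rho):=\sup_{y\in Q,\ x\in\R^d}\|\Phi(y)\|(B_\rho(x))\to0\quad\text{as }\rho\to0. \label{noconc}
\end{align}
This is the class of families used in \cite{LMN}. If $\Pi$ is the set of sweepouts homotopic to a given one in the flat topology, its \emph{width} is
\begin{align*}
L(\Pi)=\inf_{\Phi\in\Pi}\ \sup_{y\in Q}\M(\Phi(y)).
\end{align*}
All the cycles $\Phi(y)$ lie in one homology class $\eta\in H_2(N;\G)$. Our main result is the following.

\begin{theorem}\label{main}
Let $N$, $\G$ and $\Pi$ be as above. For every $\eps>0$ there is a closed branched minimal surface $u:\Sigma\to N$, oriented if $\G=\Z$, which represents $\eta$ and satisfies
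\begin{align}
L(\Pi)\le\Area(u)\le L(\Pi)+\eps.
\end{align}
\end{theorem}

\begin{remark}
The surfaces are exactly minimal for the given metric, and there is no assumption on the metric, the topology of $N$ or the codimension. We do not bound their genus as $\eps\to0$. In particular we do not prove the conjecture that min-max varifolds are as regular as area minimizers (see \cite[Section 1.2]{CZ}).
\end{remark}

The proof has three parts. The first is an energy identity in which the conformal structure may degenerate. Let $h_\tau$, $\tau\in\mathcal T$, be a family of constant curvature metrics parametrizing the Teichm\"uller space of $S$, and write $E(u,\tau)=E(u,h_\tau)$. In section 2.1 we fix an exponent $\alpha>1$ and a proper function $\ell\ge0$ on $\mathcal T$. On $\mathcal W=W^{1,2\alpha}(S,N)\times\mathcal T$ we put
\begin{align}
R(u,\tau)=\int_S(1+|\nabla u|^2)^\alpha dv_{h_\tau}+3e^{\ell(\tau)}.
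\end{align}
We write $b_1$ for the first Betti number with $\Z_2$ coefficients.

\begin{theorem}\label{ei}
Let $S$ be a closed surface, oriented if $\G=\Z$. Let $(u_k,\tau_k)\in\mathcal W$ be critical points of $E+s_kR$, $s_k\ge0$, with $E(u_k,\tau_k)$ bounded and
\begin{align}
s_kR(u_k,\tau_k)\log R(u_k,\tau_k)\to0. \label{ent}
\end{align}
Then there is a closed branched minimal surface $u:\Sigma\to N$, oriented if $\G=\Z$, such that along a subsequence
\begin{align*}
E(u_k,\tau_k)\to\Area(u)\quad\text{and}\quad (u_k)_*[S]=u_*[\Sigma]\in H_2(N;\G).
\end{align*}
Every component of $\Sigma$ has $b_1\le b_1(S)$.
\end{theorem}

The second part is a min-max theorem in which the topology of the domain varies with the parameter. A \emph{singular surface} is a finite cell complex $X$ of dimension at most two, glued affinely from simplices with distinct vertices, in which each edge is a side of exactly two triangles or of none. Nothing is required at the vertices. If $\G=\Z$, the triangles are oriented and induce opposite orientations on common edges. The sum of the triangles is a cycle $[X]$. Let $\mathcal M(X)$ be the space of continuous maps $X\to N$ which are $C^1$ on each closed cell, with the cellwise $C^1$ topology.

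A \emph{collapse} $q:X\to X'$ is a cellwise affine map, taking cells onto cells, such that each triangle of $X'$ is the image of exactly one triangle of $X$ (with its orientation, if $\G=\Z$). The map $u\mapsto u\circ q$ is continuous from $\mathcal M(X')$ to $\mathcal M(X)$. It preserves both the area and the cycle $u_\#[X']$.

A \emph{family of singular surfaces} over a triangulation of $Q$ consists of a singular surface $X_\Delta$ for each simplex $\Delta$ and a collapse $q_{\Delta\Delta'}:X_\Delta\to X_{\Delta'}$ for each face $\Delta'\subset\Delta$, compatible with composition. A \emph{map} $f$ of the family is a collection of continuous maps $f_\Delta:\Delta\to\mathcal M(X_\Delta)$ with $f_\Delta(y)=f_{\Delta'}(y)\circ q_{\Delta\Delta'}$ for $y\in\Delta'$. Homotopies are defined in the same way. The area $\Area(f_y)$ and the cycle $[f](y)=f_\Delta(y)_\#[X_\Delta]$ do not depend on the choice of $\Delta\ni y$. We set
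\begin{align*}
\omega(f)=\inf_{f'\text{ homotopic to }f}\ \max_{y\in Q}\Area(f'_y).
\end{align*}

\begin{theorem}\label{minmax}
For every map $f$ of a family of singular surfaces, $\omega(f)$ is the area of a closed branched minimal surface, oriented if $\G=\Z$, in the homology class of the cycles $[f](y)$.
\end{theorem}

The third part says that such families are as efficient as arbitrary sweepouts.

\begin{lemma}\label{approx}
For every $\Phi\in\Pi$ and $\eps>0$ there is a map $f$ of a family of singular surfaces over $Q$ such that $[f]$ is homotopic to $\Phi$ and
\begin{align*}
\max_{y}\Area(f_y)\le\sup_y\M(\Phi(y))+\eps.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{approx} to an almost optimal $\Phi$, so that $\omega(f)\le L(\Pi)+\eps$. Let $f'$ be homotopic to $f$. Then $[f']$ is continuous in the flat topology and homotopic to $\Phi$. The measure $\|[f'](y)\|$ is bounded by the push-forward under $f'_y$ of its area measure. These push-forwards have no atoms and depend continuously on $y$, so \eqref{noconc} holds. Hence $[f']\in\Pi$, and therefore $\omega(f)\ge L(\Pi)$. Now apply Theorem \ref{minmax}.
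\end{proof}

Recall that the $p$-width $\omega_p$ of mod $2$ two-cycles is the infimum of $L(\Pi)$ over the classes which detect the $p$-th power of Almgren's cohomology class $\lambda\in H^{n-2}(\mathcal Z;\Z_2)$. For $n\ge3$ it is positive and grows like $p^{(n-2)/n}$; see \cite{Guth,LMN}.

\begin{corollary}\label{coro}
\begin{enumerate}
\item There is a stationary integral varifold of mass $L(\Pi)$ which is a limit of closed branched minimal surfaces.
\item Either $L(\Pi)$ is itself the area of a closed branched minimal surface, or $N$ contains connected closed branched minimal surfaces of arbitrarily large genus and area at most $L(\Pi)+1$.
\item Every $\omega_p$ is a limit of areas of closed branched minimal surfaces.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\eps\to0$ in Theorem \ref{main}. Part (1) follows from Allard's compactness theorem and part (2) from Lemma \ref{closed} below. For part (3) take the infimum over $\Pi$.
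\end{proof}

Thus every upper bound for a positive width bounds the least area of a classical minimal surface in $N$.

We now describe earlier work. For a fixed Riemann surface, the min-max energy identity is due to Jost \cite{Jost}, with other proofs by Lamm \cite{Lamm} and, for the sphere, Colding \& Minicozzi \cite{CM}. Without an entropy condition the energy identity for the Sacks-Uhlenbeck approximation can fail \cite{LW}. For the biharmonic approximation see \cite{Lamm} and the recent neck analysis of Roberts \cite{Ro}.

Min-max theories with varying conformal structure and fixed genus were developed by Zhou \cite{Zhou}, and by Rivi\`ere and Pigati \& Rivi\`ere \cite{Ri,PR} through the viscosity method. The closest work to ours is that of Cheng \& Zhou \cite{CZ}. For $n=4,5$ they use multisections to build one family of maps from a fixed surface whose cycles form a non-trivial sweepout, and they deduce the existence of a closed branched minimal surface. In these works the width of a family of maps is at least the width of the associated family of cycles. Lemma \ref{approx} supplies the opposite inequality, for every class and in every codimension, once the topology may vary. For $n=3$ the widths are attained by embedded surfaces \cite{Pitts}.

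Several of our tools are borrowed. Condition \eqref{ent} is modelled on the entropy conditions of \cite{Lamm}, which stem from Struwe's monotonicity method \cite{St}. Section 2.3 follows \cite{SU,DT,Lamm}. Comparing the Hopf differential with its holomorphic projection is an idea from the Teichm\"uller harmonic map flow \cite{RTZ}. Our families of singular surfaces are inspired by the families with Morse singularities of Madsen \& Weiss \cite{MW}. The first three steps of section 4 are a polyhedral version of the interpolation of Almgren and Pitts, in the localized form introduced by Guth \& Liokumovich \cite{GL}.

The paper is organized as follows. In section 2 we prove Theorem \ref{ei}. There the entropy condition is used twice: it controls the concentration radius, and it makes the Hopf differential small in $L^1$ on the whole surface. In section 3 we prove Theorem \ref{minmax} by deforming over one simplex of $Q$ at a time. This is possible because points of a surface have zero capacity. In section 4 we prove Lemma \ref{approx}.

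We write $\pi$ for the nearest point projection onto $N$ and $T^\circ$ for the trace-free part of a symmetric tensor $T$. The letter $c$ denotes constants which may change from line to line.

\section{Energy identity with varying conformal structure}

In this section we prove Theorem \ref{ei}. Constants depend only on $N$ and $S$.

\subsection{The approximation and estimates for the concentration radius}
We use the following standard facts; see \cite{EE,Tr}. There are a finite-dimensional manifold $\mathcal T$ and a smooth family of metrics $h_\tau$ on $S$, such that each component has constant curvature $K\in\{-1,0,1\}$, has area one if $K=0$, and the following holds.
\begin{itemize}
\item[(T1)] Let $h'_y$ be a continuous family of smooth metrics parametrized by a closed disc. Then there are continuous families of points $\tau(y)\in\mathcal T$ and of diffeomorphisms $\varphi_y$ isotopic to the identity such that $\varphi_y^*h'_y$ is conformal to $h_{\tau(y)}$.
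\item[(T2)] Every trace-free and divergence-free (TT) symmetric tensor $\kappa$ of $h_\tau$ differs from $\partial_\xi h_\tau$, for some $\xi\in T_\tau\mathcal T$, by a Lie derivative of $h_\tau$.
\end{itemize}
On the orientation cover of $S$ fix finitely many closed curves which fill each hyperbolic component and generate the homology of each torus. Let $\ell(\tau)$ be the total length of the corresponding closed geodesics. The function $\ell$ is smooth and proper \cite{Ke}. With $\xi$ and $\kappa$ as in (T2) we have
\begin{align}
|d\ell(\xi)|\le\ell\,\|\kappa\|_{L^\infty},\qquad \on{inj}(S,h_\tau)\ge ce^{-\ell}. \label{ell}
\end{align}
The first inequality is the first variation of length. In the hyperbolic case the second holds because one of the curves crosses the collar of the shortest geodesic. In the flat case it is elementary.

Let $(u,\tau)$ be a critical point of $E+sR$ with $s\ge0$. In a conformal chart with $h_\tau=\rho^2|dx|^2$ the map $u$ solves
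\begin{align}
\on{div}(w\nabla u)+wA(u)(\nabla u,\nabla u)=0,\qquad w=1+2\alpha s(1+\rho^{-2}|\nabla u|^2)^{\alpha-1},\label{EL}
\end{align}
where $A$ is the second fundamental form of $N$. Dividing by $w$ we find, uniformly in $s$,
\begin{align}
|\Delta u|\le c(\alpha-1)\big(|\nabla^2u|+|\nabla\log\rho||\nabla u|\big)+c|\nabla u|^2.\label{cordes}
\end{align}
We only use charts in which $|\nabla\log\rho|$ is bounded by a fixed constant: rescaled isothermal discs, polar coordinates in such discs, and the standard coordinates on collars and flat cylinders.

\begin{lemma}\label{reg}
There are $\alpha\in(1,\frac32]$ and $\eps_0>0$ such that for all $s\ge0$ the critical points of $E+sR$ are smooth, and in every such chart $\int_{B_2}|\nabla u|^2\le\eps_0$ implies
\begin{align*}
\|\nabla u\|_{C^{0,1/2}(B_1)}\le c\|\nabla u\|_{L^2(B_2)}.
\end{align*}
\end{lemma}

This is \cite[Propositions 2.3 and 3.1]{SU}. The proofs given there apply without change. For $s>0$ the integrand has the growth and ellipticity of $(1+|\nabla u|^2)^\alpha$, and the estimate uses only \eqref{cordes} with $\alpha-1$ small. For $s=0$ the map is continuous and weakly harmonic. We fix $\alpha$ from now on and write $R=R(u,\tau)$. Note that $\log R>1$.

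\begin{lemma}\label{radius}
We have $\sup_S|\nabla u|\le cR^{1/(2\alpha-2)}$ and $0\le w-1\le csR$.
\end{lemma}

\begin{proof}
Let $r=c_1R^{-1/(2\alpha-2)}$. If $c_1$ is small, then $2r<\on{inj}(S,h_\tau)$ by \eqref{ell}, since $2\alpha-2\le1$. By H\"older's inequality every disc of radius $2r$ satisfies
\begin{align*}
\int_{B_{2r}}|\nabla u|^2\le cR^{1/\alpha}r^{(2\alpha-2)/\alpha}=c\,c_1^{(2\alpha-2)/\alpha}.
\end{align*}
For small $c_1$ Lemma \ref{reg} gives $|\nabla u|\le c/r$. Both claims follow.
\end{proof}

\subsection{A Hopf differential type estimate}
The tensor $(u^*g)^\circ$ is, up to a factor, the real part of the Hopf differential. Its $L^1$ norm is conformally invariant.

\begin{lemma}\label{hopf}
Every critical point of $E+sR$ satisfies
\begin{align*}
\|(u^*g)^\circ\|_{L^1(S)}\le csR\log R.
\end{align*}
\end{lemma}

\begin{proof}
Write $h=h_\tau$ and $e=1+|\nabla u|^2$, and consider the stress-energy tensor
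\begin{align*}
T=w\,u^*g-\big(\tfrac12|\nabla u|^2+se^\alpha\big)h.
\end{align*}
The derivative of $\int(\frac12|\nabla u|^2+se^\alpha)dv_h$ with respect to $h$ in the direction $\kappa$ is $-\frac12\int\langle T,\kappa\rangle$. Since $u$ is critical, $\on{div}T=0$. Since $\tau$ is critical, (T2) and \eqref{ell} give
\begin{align}
\Big|\int_S\langle T,\kappa\rangle\Big|\le csR\log R\,\|\kappa\|_{L^\infty}\quad\text{for all TT tensors }\kappa.\label{TT}
\end{align}
This remains true on the orientation cover, because $T$ is orthogonal to the anti-invariant tensors. So we may assume that $S$ is connected and oriented.

The trace $t=\on{tr}T$ satisfies $|t|\le2se^\alpha$. Hence $\|t\|_{L^1}\le csR$, and Lemma \ref{radius} gives $\|t\|_{L^\infty}\le csR^{c}$. For $q=1+1/\log R$ interpolation yields $\|t\|_{L^q}\le csR$.

Let $\bar t$ be the mean value of $t$ if $K=0$, and let $\bar t=0$ otherwise. We solve
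\begin{align*}
\Delta v+2Kv=\bar t-t.
\end{align*}
On the sphere this is possible: the first eigenfunctions satisfy $\nabla^2x_i=-x_ih$, so $\on{div}T=0$ implies $\int tx_i=0$. There we take $v$ orthogonal to the $x_i$. We claim that
\begin{align}
\|\nabla^2v\|_{L^q}\le\frac c{q-1}\|t\|_{L^q}\le csR\log R,\label{CZ}
\end{align}
with $c$ independent of $\tau$. If $K\ne0$, then $\|v\|_{L^q}\le c\|t\|_{L^q}$; for $K=-1$ this is the contraction property of the resolvent. Apply the interior Calder\'on-Zygmund estimate, whose constant is $O(1/(q-1))$, on unit discs of the universal cover, and integrate its $q$-th power over the centre in $S$. This gives \eqref{CZ}. If $K=0$, do the same on discs whose radius tends to infinity, which removes the term involving $\|v\|_{L^q}$.

The tensor $\nabla^2v-(\Delta v+Kv)h$ is divergence-free and has trace $t-\bar t$. Subtracting it and $\frac12\bar th$ from $T$, we see that $Z=T^\circ-(\nabla^2v)^\circ$ is a TT tensor. Since $\nabla^2v$ is a Lie derivative of $h$, the tensor $Z$ satisfies \eqref{TT} as well.

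TT tensors are real parts of holomorphic quadratic differentials. By Bers' duality theorem \cite{Bers}, on every hyperbolic surface
\begin{align*}
\|Z\|_{L^1}\le c\sup\Big\{\int\langle Z,\kappa\rangle:\ \kappa\text{ is TT},\ \|\kappa\|_{L^\infty}\le1\Big\}
\end{align*}
with a universal constant. On a torus this is trivial because $Z$ is parallel, and on the sphere $Z=0$. Together with \eqref{CZ} we obtain $\|T^\circ\|_{L^1}\le csR\log R$. Finally $T^\circ=w(u^*g)^\circ$ and $w\ge1$.
\end{proof}

\subsection{Estimate for the tangential component}
We use coordinates $(t,\theta)$ on cylinders.

\begin{lemma}\label{neck}
Let $sR\log R\le1$ and let $[-2,l+2]\times S^1$ be a conformal chart as above. Suppose that $\int|\nabla u|^2\le\delta$ on each of its subcylinders of length one. If $\delta$ is small, then
\begin{align*}
\int_{[0,l]\times S^1}|\nabla u|^2\le c\big(\sqrt\delta+sR\log R\big)\big(1+E(u,\tau)\big).
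\end{align*}
\end{lemma}

\begin{proof}
Let $\bar u(t)$ be the mean value of $u$ on $\{t\}\times S^1$. By Lemma \ref{reg} we have $|\nabla u|+|u-\bar u|\le c\sqrt\delta$ on $[0,l]\times S^1$. Testing \eqref{EL} there with $u-\bar u$ gives
\begin{align*}
\int w\nabla u\cdot\nabla(u-\bar u)\le c\sqrt\delta\,E(u,\tau)+c\delta.
\end{align*}
By Lemma \ref{radius}, replacing $w$ by $1$ changes the left side by at most $csR\,E(u,\tau)$. Moreover
\begin{align*}
\int\nabla u\cdot\nabla(u-\bar u)=\int|u_\theta|^2+|u_t-\bar u_t|^2.
\end{align*}
This bounds $\int|u_\theta|^2$. Since $|u_t|^2\le|u_\theta|^2+c|(u^*g)^\circ|$, Lemma \ref{hopf} bounds $\int|u_t|^2$.
\end{proof}

\subsection{Proof of the energy identity}
\begin{proof}[Proof of Theorem \ref{ei}]
We treat each component of $S$ separately and pass to subsequences freely. By \eqref{ent} and Lemmas \ref{radius} and \ref{hopf}, $w_k\to1$ uniformly and $(u_k^*g)^\circ\to0$ in $L^1$. Hence every local $C^1$ limit of the $u_k$ in conformal charts is harmonic and weakly conformal.

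By Mumford's compactness theorem and the collar lemma (see \cite{Hu}), $(S,h_{\tau_k})$ is a union of finitely many cylinders whose lengths tend to infinity and of finitely many \emph{regions}. The conformal structure of each region converges locally smoothly to that of a punctured closed surface with $b_1\le b_1(S)$. Here the core of a degenerating one-sided collar counts as a region and converges to a punctured projective plane. A degenerating flat torus or Klein bottle is decomposed in the same way, with regions converging to a twice punctured sphere or a punctured projective plane.

By Lemma \ref{reg}, on each region $u_k$ converges locally in $C^1$ away from finitely many concentration points. By the removable singularity theorem of \cite{SU}, the limit extends to a weakly conformal harmonic map of the closed surface. Near a concentration point, rescale about a maximum point of $|\nabla u_k|$ so that this maximum becomes $1$. The rescaled maps converge locally in $C^1$ to a non-constant harmonic sphere. We regard its domain as a new region, and the annulus separating it from the old region as a new cylinder. By exhausting the regions slowly enough, we arrange that the energy on each region converges to the area of its limit, and that the energy within any fixed distance of the ends of each cylinder tends to zero.

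Suppose that some cylinder contains subcylinders of length one whose energy does not tend to zero. Their distance from the ends tends to infinity. Centring at them gives a new region converging to $\R\times S^1$, with a shorter cylinder on either side. On this region either the limit is non-constant or there is a concentration point, which we treat as before. In both cases we gain a non-constant harmonic sphere. The energies of such spheres have a positive lower bound, so the procedure stops after finitely many steps.

At the end, Lemma \ref{neck} shows that the energy on all remaining cylinders tends to zero. Let $u:\Sigma\to N$ be the union of the non-constant limits. Then $E(u_k,\tau_k)\to\Area(u)$. The maps converge locally in $C^1$ on the regions and the rest has vanishing area, so $(u_k)_\#[S]\to u_\#[\Sigma]$ in the flat norm. Hence the homology classes agree for large $k$.
\end{proof}

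Fix $\eta\in H_2(N;\G)$. Let $\mathcal A_\gamma$ be the set of areas of closed branched minimal surfaces, oriented if $\G=\Z$, which represent $\eta$ and all of whose components have $b_1\le\gamma$.

\begin{lemma}\label{closed}
The set $\mathcal A_\gamma$ is closed.
\end{lemma}

\begin{proof}
By the monotonicity formula, a bound for the area bounds the number of components. So along a subsequence we may fix the topological type. After reparametrization each component is a critical point of $E$ on the corresponding space $\mathcal W$. Apply Theorem \ref{ei} with $s_k=0$ to each component.
\end{proof}

\section{Min-max for families of singular surfaces}

In this section we prove Theorem \ref{minmax}. All maps are assumed to represent the class $\eta$, which is an open and closed condition. In sections 3.1 and 3.2 we assume that $0<a<b$ and
\begin{align}
[a,b]\cap\mathcal A_\gamma=\emptyset.\label{gap}
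\end{align}

\subsection{Deformation of maps from a smooth surface}
We give $\mathcal W$ the complete Finsler metric induced by the norm of $W^{1,2\alpha}(S,\R^d)$ and a complete Riemannian metric on $\mathcal T$.

\begin{lemma}\label{flow}
Let $b_1(S)\le\gamma$ and let $\mathcal K\subset\{E\le b\}\subset\mathcal W$ be compact. Then there is a continuous flow on $\mathcal W$ along which $E$ does not increase and which moves $\mathcal K$ into $\{E<a\}$ in finite time.
\end{lemma}

\begin{proof}
By Theorem \ref{ei} and \eqref{gap}, for small $\sigma>0$ there is no critical point of $E+sR$ with
\begin{align}
a\le E\le b,\qquad 0\le s\le\frac\sigma{R\log R}.\label{range}
\end{align}
Put $F=E+\sigma\log\log R$, and take $\sigma$ so small that also $F\le b+1$ on $\mathcal K$. On the closed set $Y=\{a\le E\le b,\ F\le b+1\}$ the function $R$ is bounded. We claim that there is $\delta>0$ such that
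\begin{align}
\|dE+s\,dR\|\ge2\delta\quad\text{on }Y\text{ for all }s\text{ as in \eqref{range}}.\label{PS}
\end{align}

Otherwise there are $(u_k,\tau_k)\in Y$ and admissible $s_k\to s$ with $\|dE+s_kdR\|\to0$ at $(u_k,\tau_k)$. We may assume that $\tau_k\to\tau$, and that $u_k\to u$ uniformly and weakly in $W^{1,2\alpha}$. Test with the projection of $u_k-u$ onto $T_{u_k}N$. The terms involving the derivative of the projection are $O(\|u_k-u\|_{L^\infty})$, so
\begin{align*}
\int_S w_k\nabla u_k\cdot\nabla(u_k-u)\to0.
\end{align*}
Weak convergence and the strong monotonicity of $\zeta\mapsto(1+|\zeta|^2)^{\alpha-1}\zeta$ now give
\begin{align*}
\|\nabla(u_k-u)\|_{L^2}^2+s_k\|\nabla(u_k-u)\|_{L^{2\alpha}}^{2\alpha}\to0.
\end{align*}
If $s>0$, the convergence is strong in $\mathcal W$. If $s=0$, it is strong in $W^{1,2}$, and $s_kdR\to0$. In both cases $(u,\tau)$ is a critical point of $E+sR$. It satisfies \eqref{range} because $R$ is lower semicontinuous. This contradiction proves \eqref{PS}.

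The functionals in \eqref{PS} form the segment joining $dE$ to $dF$. By the Hahn-Banach theorem, at each point of $Y$ there is a vector $V$ with $\|V\|<1$, $dE(V)<-\delta$ and $dF(V)<-\delta$. A locally Lipschitz partition of unity then yields a bounded, locally Lipschitz vector field with $dE(V),dF(V)\le0$ on $\mathcal W$ and $dE(V)\le-\delta$ on $Y$. Its flow preserves $\{E\le b,\ F\le b+1\}$. Hence it moves $\mathcal K$ into $\{E<a\}$ by the time $1+(b-a)/\delta$.
\end{proof}

\subsection{Deformation of maps from a singular surface}
Let $X$ be a singular surface. Gluing its triangles along their common edges, with no further identifications, gives a closed surface $S$, the \emph{normalization} of $X$. Making the triangles equilateral defines a flat cone metric on $S$, whose conformal structure extends over the vertices. We use the resulting smooth structure.

Pulling back defines a continuous map from $\mathcal M(X)$ to $\mathcal H=C^0\cap W^{1,2}(S,N)$, and the area is continuous on $\mathcal H$. Since points have zero capacity, there are smooth functions $\chi:S\to[0,1]$ which vanish near the vertices and for which both $\int|\nabla\chi|^2$ and the measure of $\{\chi<1\}$ are arbitrarily small. In particular, smooth maps which are constant near the vertices are dense in $C^0\cap W^{1,2}(S,\R^d)$.

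\begin{lemma}\label{singular}
Let $b_1(S)\le\gamma$. Let $u_y\in\mathcal M(X)$ depend continuously on $y$ in a closed disc, with $\Area(u_y)<b$. For every $\eps>0$ there is a homotopy $u_{y,t}\in\mathcal M(X)$, $0\le t\le1$, with $u_{y,0}=u_y$ and
\begin{align}
\Area(u_{y,t})\le\Area(u_y)+\eps,\qquad\Area(u_{y,1})\le a+\eps.\label{mono}
\end{align}
\end{lemma}

\begin{proof}
If $S$ is empty there is nothing to prove. Otherwise we first construct such a homotopy in $\mathcal H$.

Using a partition of unity in $y$ and the projection $\pi$, approximate $u_y$ uniformly in $\mathcal H$ by a family $v_y$ which is continuous in $C^\infty(S,N)$. Join the two by the short homotopy $\pi((1-t)u_y+tv_y)$. Fix a smooth metric $h_0$ on $S$ and apply (T1) to $h'_y=v_y^*g+\delta h_0$. Then
\begin{align*}
E(v_y\circ\varphi_y,\tau(y))=E(v_y,h'_y)\le\on{vol}(S,h'_y),
\end{align*}
and the right side tends to $\Area(v_y)$ uniformly as $\delta\to0$. So we may assume that these energies are less than $b$ and less than $\Area(u_y)+\eps/2$. Apply the flow of Lemma \ref{flow} to the pairs $(v_y\circ\varphi_y,\tau(y))$ and compose the resulting maps with $\varphi_y^{-1}$. As the area is bounded by the energy, we obtain a homotopy in $\mathcal H$ which starts at $u_y$ and satisfies \eqref{mono} with $\eps/2$.

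Next we approximate this homotopy uniformly in $\mathcal H$ by one of the form
\begin{align*}
U_{y,t}=\pi\Big(\theta_0(t)u_y+\sum_{i\ge1}\theta_i(y,t)U_i\Big).
\end{align*}
Here the $U_i$ are finitely many smooth maps, constant near the vertices, and $\theta_0,\theta_1,\ldots$ is a smooth partition of unity with $\theta_0(0)=1$ and $\theta_0$ supported near $t=0$. Then $U_{y,0}=u_y$. Moreover $U_{y,t}(x)$ is $C^1$ in $(t,x)$ on each closed triangle, continuously in $y$.

Finally, with $\chi$ as above, we put
\begin{align*}
u_{y,t}(x)=U_{y,\,t\chi(x)}(x).
\end{align*}
This map equals $u_y$ near the vertices. Hence it defines an element of $\mathcal M(X)$, equal to $u_y$ on all cells which lie in no triangle. It agrees with $U_{y,t}$ on $\{\chi=1\}$. On $\{\chi<1\}$ its gradient is at most $C(1+|\nabla\chi|)$ in the cone metric, with $C$ independent of $\chi$. The area it has there is therefore as small as we like, and \eqref{mono} follows.
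\end{proof}

\subsection{Proof of the min-max theorem}
\begin{proof}[Proof of Theorem \ref{minmax}]
Choose $\gamma$ such that the normalizations of all the $X_\Delta$ have $b_1\le\gamma$. If $\omega(f)=0$, then $\eta=0$ and we take the empty surface. Suppose that $\omega(f)>0$ and $\omega(f)\notin\mathcal A_\gamma$. By Lemma \ref{closed} there are numbers $0<a<a'<\omega(f)<b$ satisfying \eqref{gap}. After a homotopy we may assume that $\Area(f_y)<b$ for all $y$.

Write $\mathcal M^b(X)=\{u\in\mathcal M(X):\Area(u)<b\}$. Consider a map of pairs
\begin{align*}
(D,\partial D)\to(\mathcal M^b(X_\Delta),\mathcal M^{a'}(X_\Delta)),
\end{align*}
where $D$ is a disc. By Lemma \ref{singular} with small $\eps$, it is homotopic through maps of pairs to a map into $\mathcal M^{a'}(X_\Delta)$. By the compression criterion it is then also homotopic to such a map relative to $\partial D$, within $\mathcal M^b(X_\Delta)$.

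By induction over the skeleta of $Q$ we construct a homotopy of $f$ along which all areas stay below $b$ and at the end of which they are below $a'$. Suppose it has been defined over the proper faces of a simplex $\Delta$. Pulling back by the collapses, which preserve area, and using $f_\Delta$, we get a continuous map
\begin{align*}
(\Delta\times\{0\})\cup(\partial\Delta\times[0,1])\to\mathcal M^b(X_\Delta).
\end{align*}
Its domain is a disc whose boundary $\partial\Delta\times\{1\}$ is mapped into $\mathcal M^{a'}(X_\Delta)$. By the previous paragraph it extends to a map $\Delta\times[0,1]\to\mathcal M^b(X_\Delta)$ which sends $\Delta\times\{1\}$ into $\mathcal M^{a'}(X_\Delta)$. This completes the induction. We conclude that $\omega(f)<a'$, a contradiction.
\end{proof}

\section{Proof of Lemma \ref{approx}}

The idea is to replace $\Phi$ by a discrete family of polyhedral cycles in which neighbouring cycles differ only inside a few small boxes. To pass from one cycle to the next we collapse these boxes.

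\begin{proof}
Let $m=\dim Q$ and $\Lambda=\sup_y\M(\Phi(y))$, and let $\mu$ be as in \eqref{noconc}. Fix $\eps\in(0,1)$ and a tubular neighbourhood $\mathcal U$ of $N$ on which $|D\pi|\le1+\eps$. We will choose first a small $r>0$ and then a small $\delta>0$. Constants $c$ depend only on $N$, $d$ and $Q$. We write $o_\delta(1)$ for terms which tend to zero as $\delta\to0$ with $r$ fixed.

\medskip
\underline{Step 1:} Polyhedral chains.

Take an edgewise subdivision of a fixed triangulation of $Q$, so fine that $\Phi$ varies by at most $\delta$ in the flat norm on each simplex. Each vertex lies in at most $c$ simplices. For each vertex $v$, the polyhedral approximation theorem (\cite[4.2.20--4.2.26]{Fe}, \cite{Fl}) gives polyhedral cycles in $\R^d$ converging to $\Phi(v)$ in the flat norm, whose masses converge and whose supports approach $N$. Their mass measures then converge weakly. So we can choose a polyhedral cycle $P_v$, supported within distance $\delta$ of $N$ and at flat distance at most $\delta$ from $\Phi(v)$, such that
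\begin{align}
\M(P_v)\le\Lambda+\delta,\qquad\|P_v\|(B_\rho(x))\le\mu(2\rho)+\delta\quad\text{for all }x\text{ and }\rho\ge r.\label{Pv}
\end{align}
Following Almgren \cite{Al62}, we use the isoperimetric inequality inductively to assign to each oriented $j$-simplex $\sigma$ a polyhedral $(j+2)$-chain $C_\sigma$. We extend this assignment linearly. The chains are supported within distance $o_\delta(1)$ of $N$ and satisfy
\begin{align}
C_v=P_v,\qquad\partial C_\sigma=C_{\partial\sigma},\qquad\M(C_\sigma)=o_\delta(1)\quad\text{for }j\ge1.\label{chain}
\end{align}

\medskip
\underline{Step 2:} Mixing the cycles $P_v$.

For each vertex $v$ we choose $a_v\in[0,r)^d$ and call the hyperplanes $\{x_i\in a_{v,i}+r\Z\}$ the walls of $v$. The walls of the vertices of $\sigma$ cut $\R^d$ into a grid $\mathcal P_\sigma$ of boxes with sides at most $r$. If $\sigma'\subset\sigma$, then $\mathcal P_\sigma$ refines $\mathcal P_{\sigma'}$. We can choose the $a_v$ so that, whenever $\sigma'\subset\sigma$, the grid $\mathcal P_\sigma$ is transverse to $C_{\sigma'}$ and
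\begin{align}
\sum_{F}\M(C_{\sigma'}\cap F)\le cr^{-j}\M(C_{\sigma'})\quad\text{for each }j,\label{slice}
\end{align}
where $F$ runs over the faces of $\mathcal P_\sigma$ of codimension $j$.

To see this, take the $a_v$ independent and uniformly distributed. Transversality holds almost surely, and \eqref{slice} holds in expectation by the coarea inequality. Each of the sums in \eqref{slice} involves at most $m+1$ of the $a_v$, and each $a_v$ occurs in at most $c$ sums. By Markov's inequality we can fix the $a_v$ one at a time so that the conditional expectation of each sum involving $a_v$ grows by a factor of at most $2c$. Each sum is affected at most $m+1$ times, and \eqref{slice} follows.

A \emph{labelling} on $\sigma$ is a function $\nu$ which assigns a vertex of $\sigma$ to each box of $\mathcal P_\sigma$. The $2^j$ boxes adjacent to a face $F$ of codimension $j$ are the vertices of a $j$-cube $F^*$ of the dual cubical complex. Subdivide $F^*$ into $j!$ simplices along monotone edge paths. Then $\nu$ is a simplicial map to $\sigma$, and so it defines a $j$-chain $\nu_\#F^*$ in $\sigma$. Co-orient $F$ by $F^*$ and put
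\begin{align*}
z(\nu)=\sum_F\pm\,C_{\nu_\#F^*}\cap F.
\end{align*}
Up to signs, $\partial(C\cap F)=(\partial C)\cap F+C\cap\partial F$. Moreover $\nu_\#$ is a chain map, and the incidences of the faces $F$ are dual to those of the cubes $F^*$. So by \eqref{chain} the boundary terms cancel for a suitable choice of signs depending only on the codimension. Thus $z(\nu)$ is a polyhedral two-cycle. It has the following properties.
\begin{itemize}
\item[(a)] If $\nu$ is a labelling on a face $\sigma'$ of $\sigma$, then $z(\nu)$ does not change when $\nu$ is regarded as a labelling on $\sigma$. Indeed, $\nu$ is constant across the new walls, so $\nu_\#F^*=0$ for every face $F$ contained in one of them.
\item[(b)] If $\nu$ and $\nu'$ agree except on certain boxes, then $z(\nu)-z(\nu')$ is supported in the closures of these boxes.
\item[(c)] The cycle $z(\nu)$ equals $\sum_DP_{\nu(D)}\cap D$, summed over the boxes $D$, plus a chain of mass $o_\delta(1)$. This follows from \eqref{chain} and \eqref{slice}.
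\item[(d)] For every vertex $v$ of $\sigma$, the difference $z(\nu)-P_v$ bounds a chain of mass $o_\delta(1)$ in $\mathcal U$. Indeed, the cone operator $v*$ is a chain homotopy from $\nu_\#$ to the constant labelling $v$, so we may take $\sum_F\pm\,C_{v*\nu_\#F^*}\cap F$.
\end{itemize}

\medskip
\underline{Step 3:} Choice of the labellings.

Only the finitely many boxes whose closure meets $\overline{\mathcal U}$ matter, and we disregard the others. For a box $D$ of $\mathcal P_\sigma$, let $\nu_\sigma(D)$ be a vertex $v$ of $\sigma$ which minimizes $\|P_v\|(D)$. Choose pairwise distinct thresholds $\vartheta(\sigma,D)\in(0,\frac1{m+1})$.

Let $t_\sigma:Q\to[0,1]$ be the barycentric coordinate of the barycentre of $\sigma$ in the barycentric subdivision. We say that $(\sigma,D)$ is \emph{active} at $y$ if $t_\sigma(y)>\vartheta(\sigma,D)$. For given $y$, the simplices with $t_\sigma(y)>0$ form a flag $\sigma_0\subset\cdots\subset\sigma_j$. For some $i_0$ we have $t_{\sigma_{i_0}}(y)\ge\frac1{m+1}$, and then all boxes of $\sigma_{i_0}$ are active. We define a labelling $\nu_y$ on $\sigma_j$ as follows: at a point $x$, use $\nu_{\sigma_i}$, where $i$ is the largest index for which the box of $\mathcal P_{\sigma_i}$ containing $x$ is active. Put $z_y=z(\nu_y)$.

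The labelling $\nu_y$ arises from $\nu_{\sigma_{i_0}}$ by overwriting it with $\nu_{\sigma_i}$ on the active boxes of $\mathcal P_{\sigma_i}$, for $i=i_0+1,\ldots,j$ in turn. Before being overwritten, the label on such a box is a single vertex of $\sigma_i$. So no step increases $\sum_D\|P_{\nu(D)}\|(D)$, and initially this sum is at most $\Lambda+\delta$. From (c) and \eqref{Pv} we get
\begin{align}
\M(z_y)\le\Lambda+o_\delta(1),\qquad\|z_y\|(B_\rho(x))\le(m+1)\mu(2\rho)+o_\delta(1)\quad\text{for }\rho\ge r.\label{zy}
\end{align}

Let $Q'$ be a subdivision of the barycentric subdivision, so fine that on each simplex every $t_\sigma$ varies by less than the smallest gap between two thresholds. For a simplex $\Delta$ of $Q'$, let $\mathcal D_\Delta$ be the union of the closures of the boxes $D$ for which the activity of $(\sigma,D)$ is not constant on $\Delta$. At most $m+1$ of the $t_\sigma$ are non-zero on $\Delta$, and each crosses at most one threshold. So $\mathcal D_\Delta$ consists of at most $m+1$ boxes. Clearly $\mathcal D_{\Delta'}\subset\mathcal D_\Delta$ for $\Delta'\subset\Delta$. By (a) and (b),
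\begin{align}
\on{spt}(z_y-z_{y'})\subset\mathcal D_\Delta\quad\text{for }y,y'\in\Delta.\label{local}
\end{align}

\medskip
\underline{Step 4:} The singular surfaces.

Triangulate the union of the supports of the finitely many cycles $z_y$ by a complex $\mathbf K$ of mesh at most $r$, so that each $z_y$ is a simplicial cycle. Fix an ordering of the triangles of $\mathbf K$.

Let $z$ be a simplicial two-cycle in $\mathbf K$. We build a singular surface $\hat z$ with the same vertices as $\mathbf K$. Take each triangle as many times as it occurs in $z$, with the corresponding orientation if $\G=\Z$. Around each edge of $\mathbf K$, group the adjacent copies into pairs according to the ordering. For $\G=\Z_2$ we pair consecutive copies. For $\G=\Z$ we pair the $i$-th copy inducing one orientation with the $i$-th copy inducing the other. This is possible because $\partial z=0$. Glue each pair along its own copy of the edge.

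For a set $W$ of vertices of $\mathbf K$, let $X(z,W)$ be the following quotient of $\hat z$. Identify all vertices in each component of the subgraph of $\mathbf K$ spanned by $W$. Collapse each cell whose vertices all lie in $W$ to the resulting point. Collapse each triangle with exactly two vertices in $W$ affinely onto an edge, identifying its other two sides.

Triangles of the last kind link the edges of $\hat z$ into paths and cycles. A path gives an edge of $X(z,W)$ which is a side of exactly two triangles, with opposite induced orientations if $\G=\Z$. A cycle gives an edge which is a side of none. So $X(z,W)$ is a singular surface. For $W\subset W'$ the quotient map $X(z,W)\to X(z,W')$ is a collapse, and these maps are compatible with composition. Finally, $X(z,W)$ depends only on the coefficients in $z$ of the triangles with a vertex outside $W$, because these determine the pairing at each edge with an endpoint outside $W$.

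For a simplex $\Delta$ of $Q'$, let $W_\Delta$ be the set of vertices of $\mathbf K$ in $\mathcal D_\Delta$. By \eqref{local}, the surface $Y_\Delta=X(z_y,W_\Delta)$ does not depend on $y\in\Delta$. For $\Delta'\subset\Delta$ we therefore have a collapse $Y_{\Delta'}\to Y_\Delta$. To a simplex $(\Delta_0\subset\cdots\subset\Delta_j)$ of the barycentric subdivision of $Q'$ we assign $Y_{\Delta_0}$. Passing to a face can only enlarge $\Delta_0$, so this defines a family of singular surfaces over $Q$.

\medskip
\underline{Step 5:} The map.

For each box in $\mathcal D_\Delta$, take a ball of radius $(\sqrt d+1)r$ containing all cells of $\mathbf K$ with a vertex in that box. Whenever the closed doubles of two balls meet, replace the two by one ball containing both. We end with at most $m+1$ balls, of radii at most $cr$, with disjoint doubles. Let $\psi_\Delta:\R^d\to\R^d$ be a smooth map which sends each ball to its centre, maps each double into itself, is the identity outside the doubles, and satisfies $|D\psi_\Delta|\le3$. Then $\psi_\Delta$ is constant on every cell with a vertex in $W_\Delta$. Hence it induces a cellwise smooth map on $Y_\Delta$, and on $Y_{\Delta'}$ for every $\Delta'\subset\Delta$, compatibly with the collapses.

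Let $y$ be a point of the simplex $(\Delta_0\subset\cdots\subset\Delta_j)$ with barycentric coordinates $t_0,\ldots,t_j$. We define
\begin{align*}
f_y=\pi\circ\Psi_y\quad\text{on }Y_{\Delta_0},\qquad\Psi_y=\sum_{i=0}^jt_i\psi_{\Delta_i}.
\end{align*}
The map $\Psi_y$ moves points by at most $cr$, so $f_y$ is well defined for small $r$ and $\delta$. It is clear that $f$ is a map of the family.

Let $z=z_{y_0}$ for some $y_0\in\Delta_0$. We have $|D\Psi_y|\le3$, and $\Psi_y$ is the identity outside at most $(m+1)^2$ balls of radius $cr$. So \eqref{zy} gives
\begin{align}
\Area(f_y)\le(1+\eps)^2\big(\Lambda+c\mu(cr)+o_\delta(1)\big).\label{final}
\end{align}
The triangles of $\hat z$ which are collapsed in $Y_{\Delta_0}$ are mapped to points by $\Psi_y$. Hence $[f](y)=(\pi\circ\Psi_y)_\#z$. By the homotopy formula, (d) and the choice of the $P_v$, the flat distance between $[f](y)$ and $\Phi(y)$ is at most $cr(\Lambda+1)+o_\delta(1)$.

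Two continuous maps $Q\to\mathcal Z$ which are sufficiently close in the flat norm are homotopic. This follows from the uniform local connectedness of $\mathcal Z$ in every degree; see \cite[Theorem 8.2]{Al62}, and \cite{Pitts} for coefficients in $\Z_2$. So if we choose first $r$ and then $\delta$ small enough, $[f]$ is homotopic to $\Phi$. By \eqref{noconc} and \eqref{final} we may also assume that $\Area(f_y)\le(1+\eps)^2(\Lambda+\eps)$ for all $y$. Since $\eps$ was arbitrary, the lemma is proved.
\end{proof}

\end{document}
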